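# Propagation of singularities and macrocausality in massive quantum field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove macrocausality, in its $C^\infty$ form, for the $\phi^4_2$ quantum field theory in its whole high temperature phase, at all energies and for all particle numbers. Thus the wave front set of the S-matrix is contained in the set of classical multiple scattering configurations of stable particles. The proof applies, in any dimension, to massive Wightman fields whose states of bounded energy are controlled by finitely many Bethe–Salpeter amplitudes. It rests on a propagation theorem along generalized broken bicharacteristics.

## 1. Introduction

In this paper we locate the physical region singularities of the scattering amplitudes of a massive relativistic quantum field. Coleman and Norton [CN] observed that Landau's equations for the singularities of a Feynman integral describe a classical process: point particles move freely and conserve energy-momentum when they meet. Chandler and Stapp [CS] and Iagolnitzer and Stapp [IS] postulated the non-perturbative counterpart, *macrocausality*. It says that if the incoming and outgoing wave packets are displaced by vectors of size $L$, in a pattern which no such process realizes, then the amplitude decays rapidly in $L$. In Sato's formulation [Sa] this is a bound on the wave front set of the S-matrix. Its derivation from field theory is an old problem; see [Ia].

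**Theorem.** *Suppose that a massive Wightman field satisfies condition (F) of Section 2. Then the scattering amplitudes of non-overlapping wave packets are $O(L^{-\infty})$ unless a generalized broken bicharacteristic joins the incoming and outgoing lines. If there are finitely many particle masses below the given energy, these bicharacteristics are the classical processes with finitely many collisions. Condition (F) holds in $\phi^4_2$ throughout the high temperature phase.*

The Wightman axioms alone give weaker restrictions, in which energy-momentum need not be carried by particles [BEG]. Assuming asymptotic completeness, Epstein, Glaser and Iagolnitzer [EGI] treated three particles below the four-particle threshold. In weakly coupled $P(\phi)_2$ models the two- and three-particle regions were analyzed in [SZ, CD], and multiparticle structure equations were obtained in [IM] for couplings that are small depending on the energy. To our knowledge, macrocausality at all energies had not been proved in any non-integrable model. We do not assume asymptotic completeness. We also do not obtain the exponential decay postulated in [IS], which corresponds to the analytic wave front set.

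The method is the one Vasy [Va] developed for many-body Schrödinger operators with bound states. One microlocalizes only in quantities which collisions preserve. One then proves that commutators are positive by combining the classical motion of separated clusters with a Mourre estimate inside each cluster.

A field theory has no position operators, and its Hamiltonian does not split into kinetic and potential parts. We therefore let the commutants act on test functions. The commutator then measures their failure to preserve the null space of the Wightman inner product. Lorentz invariance supplies the virial theorem, and an induction modeled on Froese and Herbst [FH] gives the Mourre estimate. Many-body propagation estimates were applied to similar amplitudes, for another purpose, by Dybalski and Gérard [DG].

Section 2 states the results and Section 3 sets up the calculus. The Mourre estimate is proved in Section 4 and the propagation theorem in Section 5. Section 6 treats the S-matrix. Appendix A describes the geometry of the bicharacteristics, and Appendix B verifies (F) in $\phi^4_2$.

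## 2. Notation and statement of the results

Let $\phi$ be a hermitian scalar Wightman field on $\mathbb R^{1+d}$, $d\ge1$, with unique vacuum $\Omega$, energy-momentum $P=(H,\vec P)$ and mass operator $M$. We assume $M\ge m>0$ on $\Omega^\perp$, and put $\mathcal H_E=1_{(0,E]}(H)\mathcal H$. Let $\mathcal M$ be the set of non-zero eigenvalues of $M$, embedded ones included. Let $\mathcal T$ be the countable set of their finite sums, the thresholds.

Wick products are defined recursively by
$$\phi(y_1)\cdots\phi(y_n)=\sum_{I\subset\{1,\dots,n\}}\langle\Omega,\phi(y_{I^c})\Omega\rangle:\!\phi(y_I)\!:,$$
where subproducts keep their order. For a finite sequence $h=(h_n)_{n\ge1}$ of test functions put
$$\Psi h=\sum_n\int h_n(y):\!\phi(y_1)\cdots\phi(y_n)\!:\Omega\,dy .$$
Our hypothesis involves no time evolution.

**(F)** *For every $E$ there are finitely many $h^i\in\mathcal S(\mathbb R^{(1+d)n_i})$ such that*
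$$\|\psi\|^2\le\sum_i\sum_{j\in\mathbb Z^{dn_i}}|\langle\Psi h^i_j,\psi\rangle|^2,\qquad\psi\in\mathcal H_E,$$
*where $h^i_j$ is the translate of $h^i$ by $j$ in the spatial variables.*

This is clear for a free field. It should fail if the vacuum sector contains pairs of charged particles or solitons.

Fix $E$ and let $\mathbb S^d=\mathbb R^d\cup\{\infty\}$. A *particle configuration* $\omega$ is a finite non-empty family $(x_i,k_i)$ with $x_i\in\mathbb S^d$, with $k_i$ on a forward mass shell of mass in $\mathcal M$, and with $\sum k_i^0\le E$. Its compression $\pi\omega=\sum k_i\delta_{x_i}$ records only the total momentum at each point. Let $\mathcal C$ be the set of these measures, with the weak topology.

For smooth real $\xi=(\xi_0,\dots,\xi_d)$ on $\mathbb S^d$, summing over $\nu$, put
$$\gamma(\xi)=\int\xi_\nu\,d\gamma^\nu,\qquad\dot\xi(\omega)=\sum_ik_i^\nu\,\frac{\vec k_i}{k_i^0}\cdot\nabla\xi_\nu(x_i),\qquad\theta_\xi(\gamma)=\inf_{\pi\omega=\gamma}\dot\xi(\omega).$$
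The following is an integrated form of [Va, Definition 2.1].

**Definition 2.1.** A *generalized broken bicharacteristic* is a continuous curve $\gamma_t$ in $\mathcal C$ such that, for all $\xi$ and all $t<t'$,
$$\gamma_{t'}(\xi)-\gamma_t(\xi)\ge\int_t^{t'}\theta_\xi(\gamma_u)\,du.\tag{2.1}$$

Given a bounded family $\psi_L\in\mathcal H_E$, with $L\to\infty$, let $\psi(t)=e^{-iLtH}\psi_L$. In Section 3 we define a closed set $\operatorname{WF}(\psi)\subset\mathbb R\times\mathcal C$. It describes the distribution of energy-momentum on the length scale $L$, modulo $O(L^{-\infty})$.

**Theorem 2.2.** *Assume (F). Then $\mathcal T$ is closed, and $\operatorname{WF}(\psi)$ is a union of graphs of generalized broken bicharacteristics defined on $\mathbb R$.*

A *wave packet* is an eigenvector of $M$ of the form $\Psi h$, $h\in\mathcal S$, with compact momentum support. Wave packets are dense in the eigenspace of any isolated mass.

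Let $\psi_1,\dots,\psi_n$ be wave packets with momentum supports $K_j$ and mutually disjoint sets of velocities. Translate $\psi_j$ by $La_j$, where $a_j\in\mathbb R^{1+d}$, and let $\psi^{\rm in}_{L,a}$ be the resulting incoming Haag–Ruelle state. Define $\psi^{\rm out}_{L,a'}$ similarly from $\psi'_1,\dots,\psi'_{n'}$. Take $E$ larger than the energies of both states.

We call $(a,a')$ *causal* if some generalized broken bicharacteristic is the free motion of momenta $k_j\in K_j$ along the lines $a_j+\mathbb Rk_j$ for $t\ll0$, and of momenta $k_j'\in K_j'$ along $a'_j+\mathbb Rk'_j$ for $t\gg0$.

**Theorem 2.3 (Macrocausality).** *Assume (F). Then*
$$\langle\psi^{\rm out}_{L,a'},\psi^{\rm in}_{L,a}\rangle=O(L^{-\infty}),$$
*uniformly on compact sets of non-causal $(a,a')$.*

**Proposition 2.4.** *If $\mathcal M\cap[0,E]$ is finite, the bicharacteristics joining incoming and outgoing lines are finite graphs. Their edges are freely moving particles with masses in $\mathcal M$, and energy-momentum is conserved at each vertex.*

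Suppose next that $m$ is an isolated eigenvalue carrying one scalar particle. For $n\ge2$, on the set where the incoming momenta are distinct and the outgoing momenta are distinct, write the kernel of the S-matrix as $\delta(\sum k_j-\sum k_j')\,s(k,k')$.

**Corollary 2.5.** *Assume (F). The amplitude $s$ is smooth near $(k,k')$ if, in every generalized broken bicharacteristic with these external momenta, all external lines pass through one point. In particular, the elastic two-particle amplitude is smooth at all center of mass energies outside $\mathcal T$. If $d\ge2$, the forward directions $\{k_1',k_2'\}=\{k_1,k_2\}$ are excluded here.*

Finally, consider the interaction $\frac\lambda4:\!\phi^4\!:+\frac\mu2:\!\phi^2\!:$, $\lambda>0$, on two-dimensional tori. Let $\mu_c(\lambda)$ be the infimum of those $\mu$ for which the susceptibility is bounded uniformly in the volume. For $\mu>\mu_c(\lambda)$ the infinite volume limit is unique and Euclidean invariant [BDW].

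**Theorem 2.6.** *For $\mu>\mu_c(\lambda)$ this limit defines a Wightman field which has a mass gap and satisfies (F).*

At weak coupling its lowest mass is isolated [GJS]. We do not determine the rest of $\mathcal M$.

## 3. Test functions and symbols

Fix $N$ at least as large as the degrees in (F) at energy $E+3$, and as the total degrees of the test functions defining the scattering states. Let $\mathcal E$ be the space of $h=(h_1,\dots,h_N)$ for which all the norms
$$\|h\|_k^2=\sum_{|\beta|\le k}\|\langle y^0\rangle^k\partial^\beta h\|^2_{L^2}$$
are finite. Here $y^0$ denotes all the time variables. A form is $O(\epsilon)$ if it is bounded by $C\epsilon\|h'\|_k\|h\|_k$ for some $k$.

Put $D_j=(i\partial_{y_j^0},-i\nabla_{\vec y_j})$ and $\mathsf P=(\mathsf H,\vec{\mathsf P})=\sum D_j$. Then $\Psi\mathsf P=P\Psi$.

A *symbol* is a function $c(\vec x,\eta)$ satisfying $|\partial_x^\alpha\partial_\eta^\beta c|\le C_{\alpha\beta}\langle\eta\rangle^{K+|\alpha|}$ for some $K\ge0$. Its left quantization
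$$\mathsf c=\operatorname{Op}(c)=c(\vec y/L,D)$$
is continuous on $\mathcal E$, uniformly in $L$, and commutes with $\mathsf H$. Elements of $\mathcal E$ are $O(L^{-\infty})$ at frequencies $|\eta|\ge L^{1/2}$, so the usual composition formula holds in powers of $1/L$.

Put $q_\xi=\sum_j\xi_\nu(\vec x_j)\eta_j^\nu$. A symbol is *invariant* if it is a smooth function of finitely many $q_\xi$. By the chain rule, the $1/L$ term in the composition of invariant symbols is invariant.

The Wightman inner product is
$$(h',h):=\langle\Psi h',\Psi h\rangle=\sum_{\mathcal B}w_{\mathcal B}(\bar h'\otimes h).\tag{3.1}$$
Here $\mathcal B$ runs over the partitions of the variables in which every block meets both the primed and the unprimed group, and $w_{\mathcal B}$ is the product of the truncated functions of the blocks.

Let $\rho_{\mathcal B}$ be $1$ plus the largest spatial diameter of a block. Ruelle's cluster theorem [Ru] gives, for each $l$, a $k$ such that
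$$|w_{\mathcal B}(g)|\le C\langle y^0\rangle^k\rho_{\mathcal B}(y)^{-l}\|g\|_{C^k}\tag{3.2}$$
for $g$ supported within distance $1$ of $y$. Let $N_{\mathcal B}$ be the linear space on which, in each block, the $\vec x_j$ coincide and the $\eta_j$ sum to zero.

**Lemma 3.1.** *(i) Let $\mathsf m$ be a differential operator whose coefficients, with all derivatives, are $O(\epsilon(\rho_{\mathcal B}+|y^0|)^l)$ for some $l$. Then $w_{\mathcal B}(\mathsf m(\bar h'\otimes h))=O(\epsilon)$. If $\rho_{\mathcal B}\ge R$ on the support, one gains any power of $1/R$.*

*(ii) If a symbol $c$ in both groups of variables vanishes to order $n$ on $N_{\mathcal B}$, then $w_{\mathcal B}(\mathsf c(\bar h'\otimes h))=O(L^{-n})$. If $c$ is polynomial in $\eta$, the gain in $1/R$ holds too.*

*Proof.* By Sobolev embedding, the $C^k$ norm of $\bar h'\otimes h$ on the unit cube indexed by $(j',j)$ is at most $\langle y^0\rangle^{-k}u'(j')u(j)$, with $u,u'\in\ell^2$. Quantized symbols preserve this family of bounds, since their kernels decay rapidly once a power of $1-\Delta$ is factored out.

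Every block meets both groups. Hence, for large $l$, the kernel $(\rho_{\mathcal B}+|y^0|)^{-l}$ is summable in $j$ uniformly in $j'$, and conversely. Now (3.2) and Schur's test give (i), and also (ii) for $n=0$.

For $n>0$ choose an index $b$ in each block $B$, and use Taylor's formula to write
$$c=\sum_B\Big(\sum_{j\in B}(\vec x_j-\vec x_b)\cdot c_j+\Big(\sum_{j\in B}\eta_j\Big)\cdot c_B\Big),$$
where $c_j,c_B$ vanish to order $n-1$. In the first terms, $\vec x_j-\vec x_b=(\vec y_j-\vec y_b)/L$, and $(\vec y_j-\vec y_b)w_{\mathcal B}$ has the same decay and translation invariance as $w_{\mathcal B}$.

In the last term use that $\sum_{j\in B}D_j$ annihilates $w_{\mathcal B}$. What remains is $1/L$ times a derivative of $c_B$ tangent to $N_{\mathcal B}$, which still vanishes to order $n-1$. Induction completes the proof. ∎

In particular $\Psi$ is continuous on $\mathcal E$. For invariant symbols $a,b$ the lemma gives
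$$(\mathsf ah',\mathsf bh)=(h',\operatorname{Op}(\bar ab)h)+O(L^{-1}).\tag{3.3}$$
The left side is $O(L^{-\infty})$ if $a$ and $b$ have disjoint supports as functions of the $q_\xi$. We call this *pseudolocality*.

The *defect* of an operator $\mathsf A$ is the form
$$d_{\mathsf A}(h',h)=(h',\mathsf Ah)-(\mathsf Ah',h).$$
We shall also use cutoffs depending on the set $\{\vec y_j\}$, for instance through its diameter. These are always mollified at unit scale. If such a cutoff has Lipschitz constant $1/R$ for the Hausdorff distance, its defect is $O(1/R)$ by part (i).

We now use (F) at energy $E+3$. It says that the map $u\mapsto 1_{(0,E+3]}(H)\Psi\sum u_{ij}h^i_j$ on $\ell^2$ has a bounded right inverse. Composing with a smooth cutoff in $\mathsf H$, we get a continuous linear map
$$\mathcal R:\mathcal H_{E+2}\to\mathcal E,\qquad\Psi\mathcal R=1.$$
Call $h$ *low* if its $\mathsf H$-spectrum lies below $E+1$. Taking $h'$ in the range of $\mathcal R$ in (3.3), we obtain for low $h$ and invariant $a$
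$$\|\Psi\mathsf ah\|\le C\|\Psi h\|+CL^{-1}\|h\|_k.\tag{3.4}$$

Choose a real $\chi\in C_c^\infty(-1,E+2)$ equal to $1$ on $[0,E+1]$, and put $Q_\xi=\operatorname{Re}\big(\chi(H)\Psi\mathsf q_\xi\mathcal R\chi(H)\big)$. The same pairing gives
$$Q_\xi\Psi h=\chi(H)^2\Psi\mathsf q_\xi h+O(L^{-1}\|h\|_k).\tag{3.5}$$
Thus the $Q_\xi$ are uniformly bounded, and commute with $H$ and with each other modulo $O(1/L)$.

For $n\ge2E/m$, let $\xi^1,\dots,\xi^r$ be a basis of the $\xi$ whose components are polynomials of degree at most $n$ on $\mathbb S^d\subset\mathbb R^{d+1}$. Write $q=(q_{\xi^i})$ and $Q=(Q_{\xi^i})$. An element of $\mathcal C$ has at most $E/m$ atoms, so $\gamma\mapsto(\gamma(\xi^i))$ is injective. We use this map to regard $\mathcal C$ as a subset of $\mathbb R^r$, and set $\theta_\xi=+\infty$ off $\mathcal C$. The constant $\xi$ assign a total energy-momentum to every $z\in\mathbb R^r$.

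Define $Z_n\subset\mathbb R^{1+r}$ as the complement of the largest open set $U$ with the following property. For every $a(t,q)\in C_c^\infty(U)$ and every $l$, there is a $k$ such that
$$|\langle\Psi\mathsf a(t)h',\psi(t)\rangle|\le CL^{-l}\|h'\|_k\quad\text{for all }t,h'.$$
We shall see that $Z_n\subset\mathbb R\times\mathcal C$. These sets decrease with $n$, by the composition formula, and we put $\operatorname{WF}(\psi)=\bigcap_nZ_n$.

## 4. Positive commutators

For a real invariant symbol $f$, let $\sigma_f=iL\,d_{\mathsf f}$. This hermitian form is $O(1)$, the operator $\mathsf H$ is symmetric for it, and it vanishes when both arguments lie in $\ker\Psi$. Splitting $h=\mathcal R\Psi h+(h-\mathcal R\Psi h)$, we find that for $\Psi h,\Psi h'\in\mathcal H_{E+2}$
$$|\sigma_f(h',h)|\le C\big(\|h'\|_k\|\Psi h\|+\|\Psi h'\|\,\|h\|_k\big).\tag{4.1}$$

The map $\mathcal N=\mathsf H\mathcal R-\mathcal RH$ takes values in $\ker\Psi$. Our commutator is the uniformly bounded operator $\Theta_f$ on $\mathcal H_{E+2}$ given by
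$$\langle\varphi,\Theta_f\varphi\rangle=\operatorname{Re}\sigma_f(\mathcal R\varphi,\mathcal N\varphi)=\operatorname{Re}\langle\varphi,iL[H,\Psi\mathsf f\mathcal R]\varphi\rangle .$$

It can be computed from any representative. Let $\varphi=\Psi g\in\mathcal H_{E+2}$ and $\dot g=(\mathsf H-\lambda)g$, with $\lambda$ real. Then
$$\sigma_f(g,\dot g)=\langle\varphi,\Theta_f\varphi\rangle+O(\|g\|_k\|\Psi\dot g\|).\tag{4.2}$$
Indeed, write $g=g_0+g_1$ with $g_0=\mathcal R\varphi$. Then
$$\sigma_f(g,\dot g)-\sigma_f(g_0,\dot g_0)=\sigma_f(g_1,\dot g)+\sigma_f(\dot g_0,g_1),$$
which is controlled by (4.1), while $\dot g_0=\mathcal N\varphi+\mathcal R\Psi\dot g$. If $g$ depends on $t$ with compact support, the same proof gives (4.2) integrated in $t$, with $\lambda$ replaced by $D_t=iL^{-1}\partial_t$.

**Proposition 4.1 (Mourre estimate).** *Let $z\in\mathbb R^r$ have energy at most $E$. Let $f(q)$ be a real polynomial of degree at most two, with differential $q_\xi$ at $z$. For every $\beta<\theta_\xi(z)$ there is a $K$ such that, for large $L$,*
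$$\Theta_f+K|Q-z|^2\ge\beta\quad\text{on }\mathcal H_{E+1}.\tag{4.3}$$

*Proof.* Let $p$ be the total momentum of $z$, and take $\lambda=p^0$. We use induction on $\lambda$, in steps of $m$.

Along a sequence $L\to\infty$, call a bounded sequence of low test functions $g$ *concentrated* if $\Psi(\mathsf q-z)g\to0$. If (4.3) fails, there are unit vectors $\varphi$ with $(Q-z)\varphi\to0$ and $\langle\varphi,\Theta_f\varphi\rangle\le\beta$. Cutting $\mathcal R\varphi$ off to $\mathsf H$ near $\lambda$ gives a concentrated sequence. By (4.2), it suffices to show that every concentrated sequence satisfies, along a subsequence,
$$\lim\sigma_f(g,\dot g)\ge\beta\lim\|\Psi g\|^2\quad\text{for all }\beta<\theta_\xi(z).\tag{4.4}$$
This is clear from (4.2) if $\Psi g\to0$.

We may assume $f=q_\xi$. For if $u(q)$ is affine and $u(z)=0$, then
$$d_{\mathsf u^2}(g,\dot g)=d_{\mathsf u}(\dot g,\mathsf ug)+d_{\mathsf u}(\mathsf ug,\dot g)=o(1/L)$$
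by (4.1). The difference $\operatorname{Op}(u^2)-\mathsf u^2$ also contributes $o(1/L)$, by (3.4).

*Dichotomy.* Let $w_l=\max_jy_j^l-\min_jy_j^l$ for $1\le l\le d$. Pass to a subsequence along which the distribution of $w_1$ under $|g|^2dy$ converges vaguely, and let $R\to\infty$ slowly. Cutoffs then give $g=g'+g''+o(1)$, where:

- $g'$ is supported in $w_1\le2R$, and its distribution of $w_1$ is tight;
- $g''$ is supported in $w_1\ge3R$.

Smallness in $L^2$ implies smallness in $\mathcal E$, by interpolation. By Lemma 3.1 the cross terms in (3.1) and in $\sigma_f$ tend to zero. Hence both pieces are concentrated, and both sides of (4.4) are additive. Repeat this for $g'$ with $w_2,\dots,w_d$. We are left with two cases: either some $w_l\ge3R\to\infty$ on the support, or the diameter is tight.

*The split case.* Choose $u\in[R,2R]$ such that $|g|^2$ gives mass $O(R^{-1/2})$ to the set where some $y_j^l-\min_iy_i^l$ is within $2\sqrt R$ of $u$. Remove by a cutoff the part where some such distance is less than $\sqrt R$. The sign of $y_j^l-\min_iy_i^l-u$ now divides the variables into two non-empty classes. Applying $\Psi$ to each class separately defines $\varphi'\in\Omega^\perp\otimes\Omega^\perp$.

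A partition with a block meeting both classes has $\rho_{\mathcal B}\ge\sqrt R/4$, so it contributes $o(1)$ to (3.1) and to $\sigma_f$. The other partitions give the corresponding forms of the tensor product. Apply (3.5), and the proof of (4.2) with $\mathcal R\otimes\mathcal R$. This gives
$$\|\varphi'\|=\|\Psi g\|+o(1),\qquad(Q\otimes1+1\otimes Q-z)\varphi'\to0,$$
$$\sigma_f(g,\dot g)=\langle\varphi',(\Theta_f\otimes1+1\otimes\Theta_f)\varphi'\rangle+o(1).$$

Pass to a Hilbert space ultraproduct, where the components of $Q$ commute exactly. For Borel sets $\Delta$,
$$1_\Delta(Q\otimes1)\varphi'=1_{z-\Delta}(1\otimes Q)\varphi'.$$
Therefore neither $\Theta_f\otimes1$ nor $1\otimes\Theta_f$ has cross terms between these vectors for disjoint $\Delta$.

At each $z_1$ in the spectral support of $\varphi'$, both $z_1$ and $z-z_1$ have energy at most $\lambda-m$, so (4.3) holds at both. Also $\theta_\xi(z_1)+\theta_\xi(z-z_1)\ge\theta_\xi(z)$. Hence (4.4) holds for $1_\Delta(Q\otimes 1)\varphi'$ whenever $\Delta$ lies in a small enough neighborhood of $z_1$. A finite partition of the spectral support finishes this case.

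*The tight case.* Normalize so that $\|\Psi g\|\to1$. We show that $z$ is a single particle $(x,p)$ and that $\sigma_f(g,\dot g)\to\dot\xi(x,p)$.

First we prove $\sqrt{p^2}\in\mathcal M$. Expand $g$ in Hermite functions of the times and the relative positions. By tightness, $g$ is uniformly approximated by finite sums of terms $u(\vec{\mathsf P})e$, where $e\in\mathcal S$ is fixed and $u$ is bounded in $L^2$.

Write $|u|^2=\partial_1\cdots\partial_db$ with $\|b\|_\infty\le\|u\|_2^2$. The boost generators commute with $M$ and satisfy $[K_l,b(\vec P)]=\pm iH\,\partial_lb(\vec P)$. They preserve $\Psi\mathcal S$, as does $H^{-1}$. After $d$ commutations,
$$\|1_\Delta(M)u(\vec P)\Psi e\|^2\le\|u\|_2^2\sum_\alpha\|1_\Delta(M)\varphi_\alpha\|^2,$$
with finitely many fixed vectors $\varphi_\alpha$. If $\sqrt{p^2}$ were not an eigenvalue, the sum would tend to zero as $\Delta$ shrinks to it. This is incompatible with $(P-p)\Psi g\to0$.

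Next we find $x$. Put $\mathsf e_u=\sum_ju(\vec y_j/L)D_j^0$. Tightness gives
$$H\Psi u(\vec y_1/L)g=\Psi\mathsf e_ug+o(1).$$
Thus the coordinate functions on $\mathbb S^d$, evaluated at $\vec y_1/L$, act on $\Psi g$ asymptotically as scalars. By the same identity and (3.4), such multipliers preserve the tight sequences whose images under $\Psi$ tend to zero. So all polynomials act as scalars, multiplicatively, and hence by evaluation at a point $x\in\mathbb S^d$. It follows that $z=p\delta_x$.

Now let $\mathsf B=\sum_jy_j^0\nabla u(\vec y_j/L)\cdot\vec D_j$. In each block, expand $u$ to first order about $\vec y_b/L$. Then $\mathsf e_u-L^{-1}\mathsf B$ becomes a combination of the time translation and the boosts of that block, and these annihilate $w_{\mathcal B}$. The Taylor remainder, and the terms where these generators fall on the coefficients, are $O(L^{-2}(\rho_{\mathcal B}+|y^0|)^2)$. So this operator has defect $O(L^{-2})$.

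Since $\mathsf B$ is continuous on $\mathcal E$ and $\Psi\dot g\to0$, we get
$$iL\,d_{\mathsf e_u}(g,\dot g)=i(g,[\mathsf B,\mathsf H]g)+o(1)\to\vec p\cdot\nabla u(x).\tag{4.5}$$

It remains to prove a virial identity. Consider
$$\mathsf V=L(\mathsf H\mathsf q_\xi-\mathsf e_{\xi_\nu}\mathsf P^\nu)=\sum_{j,i}L\big(\xi_\nu(\vec y_j/L)-\xi_\nu(\vec y_i/L)\big)D_i^0D_j^\nu .$$
Its defect is $O(1)$. By (4.1) and (3.4),
$$i\,d_{\mathsf V}(g,\dot g)=p^0\sigma_f(g,\dot g)-p^\nu\,iL\,d_{\mathsf e_{\xi_\nu}}(g,\dot g)+o(1).\tag{4.6}$$

Let $\kappa_R$ be a cutoff to diameter at most $2R$, equal to $1$ up to diameter $R$. The operator $\mathsf V\kappa_R$ is $O(R)$ on $\mathcal E$ and commutes with $\mathsf H$. Hence $d_{\mathsf V\kappa_R}(g,\dot g)\to0$ for fixed $R$.

Moreover its defect is $O(1)$, uniformly in $R$. On arguments supported in diameter at most $8R$ it equals
$$d_{\mathsf V}(h',\kappa_Rh)+d_{\kappa_R}(\mathsf Vh',h)+([\kappa_R,\mathsf V]h',h)=O(1).$$
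If one argument is supported in diameter at least $4R$, Lemma 3.1(i) applies instead.

The defects of $\mathsf V$ and $\mathsf V\kappa_R$ agree on arguments supported in diameter less than $R$. By tightness, (4.6) therefore tends to zero. With (4.5), this gives $\sigma_f(g,\dot g)\to\dot\xi(x,p)\ge\theta_\xi(z)$. ∎

**Corollary 4.2.** *$\mathcal T$ is closed, $\mathcal C$ is compact, and $\theta_\xi$ is lower semicontinuous, its infimum being attained.*

*Proof.* By induction on the energy, it suffices to exclude that eigenvalues accumulate at some $m_*\notin\mathcal T$ whose distance from all sums of two or more masses is positive. Take $E>m_*$ and $z=(m_*,0)\delta_0$. Choose $\xi$ with $\xi_0=0$ and $\partial_l\xi_{l'}(0)=\delta_{ll'}$. Then
$$\theta_\xi(z)=\inf\sum|\vec k_i|^2/k_i^0>0,$$
so (4.3) holds for $f=q_\xi$ with some $\beta>0$.

Let $\psi$ be a unit eigenvector of $M$, of mass $m'$, with momentum support very close to $(m_*,0)$. Approximate it in norm by $\Psi h$, where $h\in\mathcal S$ has nearly the same total momentum support. Then $e^{-iLtH}\psi$ is equally close to $\Psi\exp(-iLt(m'^2+\vec{\mathsf P}^2)^{1/2})h$. This test function moves slowly. By (3.5), $(Q-z)e^{-iLtH}\psi$ is therefore as small as we wish for $0\le t\le1$ and large $L$.

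Yet (4.3) then forces the expectation of $Q_\xi$ to increase by at least $\beta/2$ on this interval, a contradiction.

Allowing masses in $\mathcal T$ in a particle configuration changes neither $\mathcal C$ nor $\theta_\xi$, and makes the set of configurations compact. The other assertions follow. ∎

## 5. Propagation of singularities

Fix $n$ and write $Z=Z_n$. For $\zeta=(t,z)$, let $F(\zeta)\subset\mathbb R^{1+r}$ be the convex hull of the vectors $(1,\dot\xi^1(\omega),\dots,\dot\xi^r(\omega))$ with $\pi\omega=z$. It is compact.

**Proposition 5.1.** *(i) $Z\subset\mathbb R\times\mathcal C$.*

*(ii) Suppose that an open ball with center $\zeta_0$ misses $Z$, and that $\zeta\in Z$ lies on its boundary. Then some $v\in F(\zeta)$ is orthogonal to $\zeta_0-\zeta$.*

*Proof.* Norms in this proof are $L^2$ in $t$. A *representative* is a smooth family $h(t)$ such that $\Psi h(t)=\psi(t)$, all $D_t^jh$ are locally bounded in $\mathcal E$ uniformly in $L$, and the $\mathsf H$-spectrum lies below a fixed number less than $E+1$.

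It has *order $s$ in $U$* if $\mathsf aD_t^jh=O(L^{-s})$ for all $j$ and all $a\in C_c^\infty(U)$. An energy cutoff of $\mathcal R\psi(t)$ has order $0$. If there are representatives of every order in a fixed $U$, then $U\cap Z=\emptyset$, by pseudolocality and Sobolev embedding in $t$.

Let $h$ have order $s$ in $U$, and let $b\in C_c^\infty(U)$ be real. Put
$$g=\mathsf bh,\qquad\varphi=\Psi g,\qquad\langle a\rangle=\operatorname{Re}\int(h,\mathsf ah)\,dt .$$
Write $\equiv$ for equality modulo $O(L^{-2s-1})$. By pseudolocality, this is the size of the error in (3.3) for symbols supported in $U$.

Suppose that $c$ is positive on $Z\cap\operatorname{supp}b$. On $\operatorname{supp}b$ write $c=c_0+c_1^2+c_2$, where $c_0>0$ is constant and $c_2$ vanishes near $Z$. Then $\langle b^2c_2\rangle=O(L^{-\infty})$ by the definition of $Z$, and so
$$\langle b^2c\rangle\ge c_0\|\varphi\|^2-CL^{-2s-1}.\tag{5.1}$$
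In both parts we shall find such a $c$ with
$$\langle b^2c\rangle\le CL^{-2s-1}.\tag{5.2}$$

These two estimates improve the order. They give $\varphi=O(L^{-s-1/2})$. By (3.4), the same bound holds for $\Psi\mathsf a'h$ whenever $a'$ is supported in $\{b\ne0\}$. It holds for the $D_t$-derivatives too, since $\dot h=(\mathsf H-D_t)h$ lies in $\ker\Psi$. Then
$$(1-\mathsf a')h+\mathcal R\Psi\mathsf a'h,$$
with an energy cutoff on the second term, is a representative of order $s+\frac12$ in the interior of $\{a'=1\}$. Iterating on decreasing neighborhoods, all containing a fixed neighborhood of $\zeta$, shows that $\zeta\notin Z$.

For (i), points of energy greater than $E$ are clearly outside $Z$. If $z\notin\mathcal C$ has energy at most $E$, use (4.3) with $f=0$ and $\beta=1$. With (3.5), this gives (5.2) for $c=1-K|q-z|^2$, which is positive near $z$.

For (ii), suppose that no such $v$ exists. Move $\zeta_0$ towards $\zeta=(t_*,z)$, so that the closed ball through $\zeta$ meets $Z$ only there. Let $f=-|(t,q)-\zeta_0|^2$. By convexity, $df(\zeta)$ has a strict sign on $F(\zeta)$. Assume that it is positive. Then Proposition 4.1 holds with some $\beta>-\partial_tf(\zeta)$, and
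$$c=\partial_tf+\beta-K|q-z|^2$$
is positive on the intersection of $Z$ with a slightly larger ball $U$.

Take $b=b_0(f)$, supported in $U$ and positive on a ball containing $\zeta$. Take $a=a_0(f)$, with the same support and $a_0'=b_0^2$. Integrating the $t$-derivative of $(h,\mathsf ah)$ gives
$$0=\langle\partial_ta\rangle+\operatorname{Re}\int\sigma_a(h,\dot h)\,dt.$$

The function $a(q)-a(q')-b(q)b(q')(f(q)-f(q'))$ vanishes to second order at $q=q'$. So Lemma 3.1(ii) gives
$$\int\sigma_a(h,\dot h)\,dt\equiv\int\sigma_f(\mathsf bh,\mathsf b\dot h)\,dt\equiv\int\sigma_f(g,\dot g)\,dt .$$
Here the $1/L$ term of the composition $\mathsf f\mathsf b$ is harmless: it is invariant and $\Psi\dot h=0$, so (3.4) gains another $1/L$. Also $\Psi\dot g=O(L^{-s-1})$. Hence (4.2) yields
$$0\equiv\langle b^2\partial_tf\rangle+\int\langle\varphi,\Theta_f\varphi\rangle\,dt.$$
Now (4.3) gives (5.2). If the sign is negative, multiply this identity by $-1$ and apply Proposition 4.1 to $-f$. In either case $\zeta\notin Z$, a contradiction. ∎

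*Proof of Theorem 2.2.* We use the polygon construction from the invariance theorems of Nagumo and Bony [Bo]. Start at a point of $Z$. Given $\zeta_j$, choose a nearest point $\bar\zeta_j\in Z$, and choose $v_j\in F(\bar\zeta_j)$ orthogonal to $\zeta_j-\bar\zeta_j$. Put $\zeta_{j+1}=\zeta_j+\delta v_j$, where $\delta$ has either sign. Then
$$\operatorname{dist}(\zeta_{j+1},Z)^2\le\operatorname{dist}(\zeta_j,Z)^2+C\delta^2 .$$
As $\delta\to0$, a subsequence of the polygons converges locally uniformly to a curve in $Z$.

By lower semicontinuity and Fatou's lemma, this curve satisfies (2.1) for polynomial $\xi$ of degree at most $n$. Now start from a point of $\operatorname{WF}(\psi)$ and let $n\to\infty$. The Arzelà–Ascoli theorem gives a curve in every $Z_n$ which satisfies (2.1) for all polynomial $\xi$. These are dense in $C^1$, so the curve is a generalized broken bicharacteristic. ∎

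## 6. Scattering matrices

*Proof of Theorem 2.3.* Suppose that the amplitude is at least $L^{-l}$ in modulus along a sequence on which $(a,a')$ converges. We show that the limit is causal.

Write $\psi_j=\Psi h^j$, and let $\omega_j$ be the corresponding dispersion relation. We may take the total momentum support of $h^j$ in an arbitrarily small neighborhood of $K_j$. Put
$$h(t)=\bigotimes_j\exp\big(-iL(t-a_j^0)\omega_j(\vec{\mathsf P})-iL\vec a_j\cdot\vec{\mathsf P}\big)h^j.$$
This family is bounded in $\mathcal E$. By non-stationary phase, its $j$th factor is microlocalized where the total momentum $k$ is near $K_j$ and all positions equal $L(\vec a_j+(t-a_j^0)\nabla\omega_j(\vec k))$.

Choose $T$ so that for $t\le1-T$ these regions are separated by $cL|t|$. In (3.1), partitions linking different factors then contribute $O((L|t|)^{-\infty})$. Since $\Psi(\mathsf H-\omega_j(\vec{\mathsf P}))h^j=0$, the derivative of $e^{iLtH}\Psi h(t)$ has the same bound. This is the Haag–Ruelle construction, and it gives
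$$e^{-iLtH}\psi^{\rm in}_{L,a}=\Psi h(t)+O(L^{-\infty}),\qquad t\le1-T.$$
By pseudolocality, the wave front set of the incoming state at time $-T$ lies in the set of free incoming configurations.

After increasing $T$, the outgoing state at time $T$ is likewise $\Psi h'+O(L^{-\infty})$. Here $h'$ is microlocalized arbitrarily near the compact set of free outgoing configurations. Suppose that this set missed $\operatorname{WF}(\psi^{\rm in})$ at time $T$. Then it would miss some $Z_n$, and we would have $h'=\mathsf c(T)h'+O(L^{-\infty})$ with $c$ supported off $Z_n$. The amplitude would be $O(L^{-\infty})$, contrary to assumption.

So the two sets meet. By Theorem 2.2, a bicharacteristic on $[-T,T]$ joins a free incoming configuration to a free outgoing one. Extend it by free motion. ∎

*Proof of Corollary 2.5.* With spatial displacements, the amplitude in Theorem 2.3 is a localized Fourier transform of the kernel. Shrink the momentum supports, keeping $T$ fixed, and use the compactness of the set of bicharacteristics. We see that every covector in the wave front set of the kernel comes from a bicharacteristic with exactly the given momenta.

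Displacements for which all lines meet at a point are conormal to $\{\sum k_j=\sum k_j'\}$. If only these occur, $s$ has empty wave front set near $(k,k')$.

Consider now two particles. An atom of mass $m$ cannot split, so by Appendix A it moves freely until it meets another atom. If the incoming lines never meet, which requires $d\ge2$, the process is forward. Otherwise $\gamma_t$ is a single atom both when the incoming lines meet and when the outgoing lines meet.

Let $p$ be the total momentum, $v=\vec p/p^0$, and
$$A(t)=\int(x-vt)\cdot(d\vec\gamma_t-v\,d\gamma_t^0).$$
This vanishes at both of those times. But (2.1) gives $\dot A\ge\min_\omega\sum|\vec k_i-vk_i^0|^2/k_i^0$, which is positive if $\sqrt{p^2}\notin\mathcal T$. So the two times coincide, and all four lines meet. ∎

## Appendix A. Geometry of the broken bicharacteristics

By Riemann sums, (2.1) extends to time-dependent $\xi$, with the additional term $\gamma_t(\partial_t\xi)$. Taking only $\xi_0$ non-zero gives the continuity equation
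$$\partial_t\gamma^0+\operatorname{div}\vec\gamma=0.$$
So supports move with speed at most $(1-m^2/E^2)^{1/2}<1$, and bounded supports stay bounded.

Every atom has energy at least $m$. Hence, for $t$ near $t_0$, all atoms of $\gamma_t$ are near atoms of $\gamma_{t_0}$. The part near each of these satisfies (2.1) by itself, and has constant total momentum.

*Proof of Proposition 2.4.* By compactness in $t$ and time reversal, it suffices to show that if $\gamma_0=p\delta_0$, then $\gamma$ is free on some interval $(0,\epsilon)$.

With Minkowski products, put $X=(t,x)$, $\hat X=X/\sqrt{X^2}$ and
$$\tau(t)=\int\hat X\cdot d\gamma_t.$$
This bounded function is the analogue of the radial momentum in [Va]. For a particle of mass $m_i$ we have $k_i\cdot\hat X\ge m_i$, and along free motion
$$\frac d{dt}(k_i\cdot\hat X)=\frac{m_i^2-(k_i\cdot\hat X)^2}{k_i^0\sqrt{X^2}}\le-\frac ct(k_i\cdot\hat X-m_i).$$
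Thus (2.1) gives
$$t\dot\tau\le-c\operatorname{dist}(\tau,\mathcal T\cap[0,\tau]).$$

Let $\tau_0=\lim_{t\downarrow0}\tau(t)$, and suppose that $\tau(t)<\tau_0$ for all $t>0$. Only finitely many sums of masses occur, so $t\dot\tau\le-c'<0$ near $0$. This contradicts the boundedness of $\tau$.

Therefore $\tau$ is constant near $0$. For almost every small $t$, the measure $\gamma_t$ then consists of particles with $k_i$ parallel to $X$. The continuity equation shows that the distribution of energy in the variable $x/t$ is constant. So $\gamma$ consists of free particles leaving the origin. ∎

## Appendix B. The $\phi^4_2$ model

We prove Theorem 2.6. The idea is that a noisy observation of the Euclidean field retains a fixed fraction of any state of bounded energy, and that this fraction has low polynomial degree. We use Eldan's stochastic localization [El], with derivative bounds as in [MS]. Combining such a flow with the inequality of [DSS] is due to Bauerschmidt and Dagallier [BD].

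### B.1. The lattice model

The infinite volume measure is a limit of lattice measures $\nu\propto e^{-\mathcal A}$ on square tori [GRS]. We take even integer sides tending to infinity, and dyadic spacings $a\to0$. Here
$$\nabla\mathcal A=(1-\Delta)\phi+j,\qquad j=\lambda\phi^3+\mu_a\phi,\qquad\mu_a=-3\lambda G(0)+O(1),$$
where $G=(1-\Delta)^{-1}$. Gradients and norms refer to the inner product $a^2\sum uv$. All constants below are uniform along this sequence.

For a function $w\ge0$, let $\nu_{h,w}\propto e^{\langle h,\phi\rangle-\langle w,\phi^2\rangle/2}\nu$. Let $S_s$ be the two-point function of $\nu_{0,s}$, and $S=S_0$. Since $\mu>\mu_c$, we can arrange $\|S\|_1\le\chi<\infty$. We use three known bounds:
$$0\le\operatorname{Cov}_{h,w}(\phi(x),\phi(y))\le S_s(x-y)\le S(x-y)\quad\text{if }w\ge s\ge0,\tag{B.1}$$
$$\|S_s-(1+s-\Delta)^{-1}\|_1\le\varrho(s),\qquad\varrho\in L^1(0,\infty),\tag{B.2}$$
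$$\hat S(p)\le\min(\chi,\hat p^{-2}).\tag{B.3}$$

The first combines the FKG, Griffiths and Ding–Song–Sun inequalities; see [BD, Section 2]. The second is [BD, Section 4.1] for large $s$, and follows from $\|S\|_1\le\chi$ for the remaining $s$. The third is the infrared bound [FSS], with $\hat p^2$ the symbol of $-\Delta$.

By (B.1), $\mathbb Ee^{\phi(f)}\le e^{\chi\|f\|^2/2}$, so all moments converge.

### B.2. Noisy observations

Let $B_s$ be an independent Brownian motion in $L^2$, and observe $Y_s=1_\Lambda(s\phi+B_s)$ in a union $\Lambda$ of unit squares. The conditional law of $\phi$ at time $s$ is $\nu_{Y_s,s1_\Lambda}$; we indicate it by a subscript $s$. We have
$$\nabla_Y\mathbb E_sF=1_\Lambda\operatorname{Cov}_s(F,\phi).$$
Let $\Gamma_s$ be the conditional covariance of $1_\Lambda\phi$.

The innovation $dW=dY-1_\Lambda\mathbb E_s\phi\,ds$ is a Brownian motion. The drift is Lipschitz by (B.1), so $Y$ is a functional of $W$. Its Malliavin derivative $\mathcal D_rY_s=J(s,r)$ solves $\partial_sJ=\Gamma_sJ$ with $J(r,r)=1$.

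**Lemma B.1.** *Let $\omega_R(x)=\min(1,|x|/R)$. There are kernels $k_T\ge0$ such that, whenever $w\ge T\ge0$,*
$$|\operatorname{Cov}_{h,w}(F,F')|\le\iint k_T(x-y)\,\|\nabla_xF\|_{L^2(\nu_{h,w})}\|\nabla_yF'\|_{L^2(\nu_{h,w})},$$
$$\|k_T\|_1\le\frac C{1+T},\qquad\int\omega_Rk_T\le\frac C{1+T}\int_T^\infty\!\!\int\omega_RS_s\,ds.$$

*Proof.* Start from $\nu_{h,w}$ and observe on the whole torus. By (B.1), $J(s,r)$ is bounded entrywise by the convolution exponential of $\int_r^sS_{T+u}du$. Apply the Clark–Ocone formula to $F(Y_s/s)$ and $F'(Y_s/s)$, and let $s\to\infty$. This gives the inequality, with $k_T$ a limit point of
$$s^{-2}\int_0^s\exp_*\Big(2\int_r^sS_{T+u}du\Big)dr.$$
The bound on its mass follows from (B.2). The last bound follows because $\omega_R$ is subadditive. ∎

In particular all $\nu_{h,w}$ satisfy a uniform Poincaré inequality. So does $\nu$ conditioned on a time slice, which is a limit of such measures. Since $\int\omega_1S_s\le\varrho(s)+C(1+s)^{-3/2}$, we also have
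$$T\int_{|x|\ge1}k_T\to0\quad\text{as }T\to\infty.\tag{B.4}$$

For $\Lambda\subset\Lambda'$, condition on the observation in $\Lambda$, and apply the Poincaré inequalities of $\phi$ and $B_s$. This gives
$$\|\mathbb E_s^{\Lambda'}F-\mathbb E_s^\Lambda F\|_2^2\le(s+Cs^2)\,\mathbb E\|1_{\Lambda'\setminus\Lambda}\operatorname{Cov}_s^{\Lambda'}(F,\phi)\|^2.\tag{B.5}$$

**Lemma B.2.** *Let $A$ depend on the field outside a time strip $[t_0,t_1]$, and put*
$$F_t=\mathbb E[A\mid\phi_{[t_0+t,t_1-t]}]-\mathbb EA.$$
*For integers $\ell\ge1$ with $2\ell+1\le t_1-t_0$, there is a centered $\tilde F$, depending on the field in the strip, such that*
$$\|\tilde F\|_2\le\|F_0\|_2,\qquad\|\nabla\tilde F\|_2\le\tfrac2\ell\|F_0\|_2,\qquad\mathbb E[F_0\tilde F]\ge\|F_\ell\|_2^2-\sqrt{a/\ell}\,\|F_0\|_2^2.$$
*This remains true conditionally on a slice outside the strip.*

*Proof.* By the Markov property, $F_t$ depends only on the two boundary slices of its strip. Let $F_t'$ be its conditional expectation given all other slices. Then
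$$\|F_t-F_t'\|_2\le\delta_t:=\|F_t-F_{t+a}\|_2,\qquad\sum_t\delta_t^2\le\|F_0\|_2^2.$$

Given the other slices, the action of these two has Hessian at least $2a^{-2}+\mu_a\ge a^{-2}$. By the Brascamp–Lieb inequality their covariance is at most $a^2$. The gradient of $F_t'$ lives on the adjacent slices, where it equals $a^{-2}$ times the conditional covariance of $F_t$ with the neighboring field. Hence $\|\nabla F_t'\|_2^2\le2a^{-2}\delta_t^2$.

Take $\tilde F=(a/\ell)\sum_{0<t\le\ell}F_t'$. Each slice carries at most two of the gradients, which gives the gradient bound. The last bound follows from $\mathbb E[F_0F_t]\ge\|F_\ell\|_2^2$ and Cauchy–Schwarz. ∎

With the Poincaré inequality, this gives $\|F_\ell\|_2\le\frac12\|F_0\|_2$ for a fixed large $\ell$. Iterating, along either axis, we obtain for some $\eta>0$
$$\|F_\ell\|_2\le Ce^{-\eta\ell}\|F_0\|_2,\qquad\int_{|x|\ge R}S\le Ce^{-\eta R}.\tag{B.6}$$
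In particular $\int_{|x|\ge R}k_0\to0$ uniformly as $R\to\infty$.

The limit measure is reflection positive, Euclidean invariant and sub-Gaussian, and it mixes exponentially. Osterwalder–Schrader reconstruction [GJ] gives a Wightman field with a unique vacuum and a mass gap.

Let $A$ be a centered real polynomial in fields with compactly supported test functions at negative times. Let $\psi$ be the vector defined by its reflection. For a fixed strip with $t_0\ge0$,
$$\|\mathbb E[A\mid\phi_{[t_0,t_1]}]\|_2\to\|e^{-t_0H}\psi\|.\tag{B.7}$$
To see this, note that the left side lies between the norms obtained by conditioning on the slice $t_0$ and on the half torus starting there. By reflection symmetry the latter converges to the right side. It involves only the slice $t_0$ and the opposite slice. By (B.6), applied conditionally on the slice $t_0$, the opposite slice contributes $o(1)$.

Let $\Pi_b$ be averaging over squares of dyadic side $b$. For a unit square $\square$, put $X=1_\square(1-\Pi_b)$.

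**Lemma B.3.** *Consider a Gaussian observation whose conditional laws are proportional to $e^{\langle h,\phi\rangle-\langle\phi,K\phi\rangle/2}\nu$, with an operator $0\le K\le T$. Then the conditional covariances satisfy*
$$\|X\operatorname{Cov}(\phi,\phi(e))\|\le\epsilon_b\|e\|+\Xi\,(\operatorname{Var}\phi(e))^{1/2},\qquad\mathbb E\,\Xi^2\le\epsilon_b^2,$$
*where $\epsilon_b\to0$ as $b\to0$, for fixed $T$.*

*Proof.* Integration by parts under $\nu$ shows that the covariance of $j$ has symbol
$$(1+\hat p^2)^2\hat S-(1+\hat p^2)+3\lambda\mathbb E\phi(0)^2+\mu_a .$$
This is bounded by (B.3), which also gives $\mathbb E\phi(0)^2\le G(0)+C$.

Integration by parts under the conditional law gives
$$\operatorname{Cov}(\phi,\phi(e))=Ge-\operatorname{Cov}(G(j+K\phi),\phi(e)).$$
Let $\Xi^2$ be the conditional expectation of $\|XG(j+K\phi)\|^2$. Then $\mathbb E\,\Xi^2\le C_T\|XG\|_{HS}^2$, and $\|XG\|_{HS}\to0$ uniformly as $b\to0$. ∎

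### B.3. Proof of (F)

Fix $\epsilon>0$, and take $A$ as above with $\|\psi\|=1$. The parameters and test functions chosen below depend on $\epsilon$, but not on $A$. Observe in the strip $\Lambda=\{0\le t<7\}$, and put $A_0=\mathbb E[A\mid\phi_\Lambda]$. By (B.7), $\|A_0\|_2\to1$.

*Step 1: the observation detects $\psi$.* Apply Lemma B.2 to $[1,6]$ with $\ell=1$. Lemma B.1, (B.4) and (B.5), with $\Lambda'$ the whole torus, give
$$\|\tilde F-\mathbb E_T\tilde F\|_2^2\le C\Big(T^{-1}+T^2\Big(\int_{|x|\ge1}k_T\Big)^2\Big)\le\epsilon^2$$
for a large integer $T$. Pairing $\Phi=\mathbb E_TA=\mathbb E_TA_0$ with $\tilde F$, and using (B.7), we get
$$\|\Phi\|_2\ge\|e^{-2H}\psi\|^2-\epsilon-o(1).$$

*Step 2: low degree and low frequency.* We have $\mathcal D_r\Phi=J(T,r)^*\operatorname{Cov}_T(A_0,1_\Lambda\phi)$, so $\mathbb E\|\mathcal D\Phi\|^2\le C_T$. Hence $\Phi$ is within $\epsilon$ of its projection $\Phi_N$ to the Wiener chaoses of order at most some $N$.

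Let $\Pi$ be averaging over the cubes of side $b$ in $[0,T]\times\Lambda$. Put $u=(1-\Pi)\mathcal D\Phi_N$ and $v_s=\int_0^su_r\,dr$. We claim that
$$\mathbb E\|\Gamma_sv_s\|^2\le o(1)\,\mathbb E\|u\|^2\quad\text{as }b\to0.\tag{B.8}$$

First, $\|\Pi_bv_s\|\le\sqrt b\,\|u\|$. Next, each $\|\Gamma_s(1-\Pi_b)1_\square\|$ is bounded by $\chi$, and is small in $L^2$ by Lemma B.3. Hypercontractivity bounds the $L^4$ norm of $\|1_\square v_s\|$ by a constant times its $L^2$ norm. Hölder's inequality thus gives the claim for each square.

To sum over squares, cut off the output of each square at distance $R$. The pieces kept overlap $O(R^2)$ times. By (B.1), the pieces discarded form an operator of norm at most $\int_{|x|\ge R}S$. Letting $b\to0$ and then $R\to\infty$ proves (B.8).

Now put
$$z=\int_0^TJ(T,r)u_r\,dr=v_T+\int_0^TJ(T,s)\Gamma_sv_s\,ds.$$
Since $u$ has chaos order less than $N$,
$$\mathbb E\|u\|^2=\mathbb E\langle u,\mathcal D\Phi\rangle=\mathbb E\operatorname{Cov}_T(A_0,\phi(z))\le\|A_0\|_2(\mathbb E\langle z,\Gamma_Tz\rangle)^{1/2}.$$
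By (B.8), we can fix $b$ so that $\mathbb E\|u\|^2\le\epsilon^2$. Then $\Phi_N$ is within $\epsilon$ of its projection to the polynomials in the normalized increments $W_\alpha$ of $W$ over the cubes.

The coefficients of this projection are the joint cumulants $\kappa(A,W_{\alpha_1},\dots,W_{\alpha_n})$. The terms containing a cube in $|x|>R$ have total squared norm at most $\mathbb E\|1_{|x|>R}\mathcal D\Phi\|^2$. For fixed $A$ this tends to zero uniformly as $R\to\infty$, because Lemma B.1 gives
$$|\mathcal D_r\Phi|\le\exp_*(TS)*k_0*(\mathbb E_T|\nabla A|^2)^{1/2}.$$
So in any joint limit law of $(\phi,B,(W_\alpha))$,
$$\Big(\sum_{n=1}^N\sum_\alpha|\kappa(A,W_{\alpha_1},\dots,W_{\alpha_n})|^2\Big)^{1/2}\ge\|e^{-2H}\psi\|^2-3\epsilon.\tag{B.9}$$
Up to integer spatial translations there are finitely many $W_\alpha$.

*Step 3: the limiting $W_\alpha$ are almost local functions of $(\phi,B)$.* On the lattice, $dW=dB+(\phi-\mathbb E_s\phi)ds$ in $\Lambda$. Define $W_\alpha^R$ by using only the observation in the part $\Lambda_R$ of $\Lambda$ within $R$ unit columns of $\alpha$. By (B.5) and (B.6), $W_\alpha-W_\alpha^R$ is exponentially small in $L^2$. By interpolation it is so in every $L^p$, $p<\infty$. Include the $W_\alpha^R$ in the joint limit.

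Fix $R$, $s$ and a test function $e$, and observe in $\Lambda_R$. First reveal $\Pi_{b'}Y_s$, and then reveal $(1-\Pi_{b'})Y_r$ as $r$ increases to $s$. The conditional expectations of $\phi(e)$ form a martingale with quadratic variation
$$\int_0^s\|1_{\Lambda_R}(1-\Pi_{b'})\operatorname{Cov}(\phi,\phi(e))\|^2dr.$$
By Lemma B.3 and Doob's inequality, its square root tends to zero in $L^1$ as $b'\to0$. The Burkholder–Davis–Gundy inequality then shows that $\mathbb E_s\phi(e)$ is uniformly approximated in $L^1$ by $\mathbb E[\phi(e)\mid\Pi_{b'}Y_s]$.

By Bayes' formula, the latter is a continuous function of finitely many variables, and it converges locally uniformly in the continuum limit. Moreover $\|\mathbb E_s\phi(e)-\mathbb E_{s'}\phi(e)\|_2^2\le C|s-s'|$, so the $s$-integral can be replaced by Riemann sums. Consequently, in the limit law, $W_\alpha^R$ is a function of $(\phi,B)$ in $\Lambda_R$.

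*Step 4: replacement by fields.* From now on we work in the limit. Let $X^1,\dots,X^n$ be functions of $(\phi,B)$ in $\Lambda\cap\{|x|\le R\}$, with translates $X^i_j$. Then
$$\sum_{j\in\mathbb Z^n}|\kappa(A,X^1_{j_1},\dots,X^n_{j_n})|^2\le CR^n\prod_i\|X^i\|_{4n}^2.\tag{B.10}$$
Indeed, the cumulant is the pairing of $A$ with the Wick product of the $X^i_{j_i}$. Reflection positivity gives $|\mathbb E[AX]|\le\|X\|_2$ for $X$ depending on $B$ and on the field at positive times. The Gram matrix of the Wick products has the form (3.1). By (B.6) its cumulants decay exponentially beyond distance $CR$, so Schur's test applies.

Using (B.10) and multilinearity, replace $W_\alpha$ in (B.9) first by $W_\alpha^R$, summing the telescoping series in $R$. Then replace it by a polynomial in finitely many smeared $\phi$ and $B$. Polynomials are dense in $L^{4N}$, since exponential moments are finite. The total error can be made less than $\epsilon$.

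Next expand each cumulant of products as a sum over connected partitions of the factors. The block containing $A$ contains at least one other factor, and it vanishes if it contains a $B$. The other blocks tie all remaining indices to the indices of this block, with exponential decay. By Young's inequality, the left side of (B.9) is therefore at most $\epsilon$ plus a finite sum of terms
$$C\,\big\|\kappa\big(A,\phi(f_1)_{j_1},\dots,\phi(f_n)_{j_n}\big)\big\|_{\ell^2(\mathbb Z^n)},\tag{B.11}$$
with $f_i\in L^2$ of bounded support in $\Lambda$.

*Step 5: return to real time.* Divide time into short intervals, assigned cyclically to $i=1,\dots,n$. Replace $f_i$ by $n$ times its restriction to the $i$th family. These restrictions converge weakly to $f_i$ as the intervals shrink. By (B.3) the corresponding fields converge in $L^2$, hence in $L^{4n}$.

By (B.10), at the cost of one more $\epsilon$ and finitely many more terms, we may therefore assume that the $f_i$ in (B.11) are smooth, with time supports in disjoint increasing intervals of $(0,7)$.

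Let $\vartheta$ be smooth, equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. Define $h$, up to normalization, by
$$\hat h(\eta)=\prod_{i=1}^n\vartheta(\eta_i^0+\dots+\eta_n^0)\int f_i(t,x)e^{-t\eta_i^0-ix\eta_i^1}\,dt\,dx .$$
The ordering of the times makes $h$ a Schwartz function. By the spectrum condition, the factors $\vartheta$ equal $1$ on the Fourier support of every term of the Wick product applied to $\Omega$. Thus $\Psi h_j$ is the Osterwalder–Schrader vector of the Euclidean Wick product, and the cumulant in (B.11) is $\langle\psi,\Psi h_j\rangle$.

We have found finitely many $h^i$, independent of $\psi$, such that
$$\|e^{-2H}\psi\|^2\le5\epsilon+C\Big(\sum_{i,j}|\langle\Psi h_j^i,\psi\rangle|^2\Big)^{1/2}.$$
By the continuity of $\Psi$ on $\mathcal E$, this extends to all real unit vectors in $\Omega^\perp$. For $\psi\in\mathcal H_E$ take $\epsilon=e^{-4E}/10$. Since $H$ and the vectors $\Psi h^i_j$ are real, complexification gives (F). ∎

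## References

[BD] R. Bauerschmidt and B. Dagallier, *Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures*, Comm. Pure Appl. Math. 77 (2024); arXiv:2202.02295.

[BDW] R. Bauerschmidt, B. Dagallier and H. Weber, *Holley–Stroock uniqueness method for the $\varphi^4_2$ dynamics*, arXiv:2504.08606.

[Bo] J.-M. Bony, *Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés*, Ann. Inst. Fourier 19 (1969).

[BEG] J. Bros, H. Epstein and V. Glaser, *Local analyticity properties of the $n$ particle scattering amplitude*, Helv. Phys. Acta 45 (1972).

[CS] C. Chandler and H. P. Stapp, *Macroscopic causality conditions and properties of scattering amplitudes*, J. Math. Phys. 10 (1969).

[CN] S. Coleman and R. E. Norton, *Singularities in the physical region*, Nuovo Cimento 38 (1965).

[CD] M. Combescure and F. Dunlop, *Three-body asymptotic completeness for $P(\phi)_2$ models*, Comm. Math. Phys. 85 (1982).

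[DSS] J. Ding, J. Song and R. Sun, *A new correlation inequality for Ising models with external fields*, arXiv:2107.09243.

[DG] W. Dybalski and C. Gérard, *A criterion for asymptotic completeness in local relativistic QFT*, arXiv:1308.5187.

[El] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).

[EGI] H. Epstein, V. Glaser and D. Iagolnitzer, *Some analyticity properties arising from asymptotic completeness in quantum field theory*, Comm. Math. Phys. 80 (1981).

[FH] R. Froese and I. Herbst, *A new proof of the Mourre estimate*, Duke Math. J. 49 (1982).

[FSS] J. Fröhlich, B. Simon and T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Comm. Math. Phys. 50 (1976).

[GJ] J. Glimm and A. Jaffe, *Quantum Physics*, 2nd ed., Springer, 1987.

[GJS] J. Glimm, A. Jaffe and T. Spencer, *The Wightman axioms and particle structure in the $P(\phi)_2$ quantum field model*, Ann. of Math. 100 (1974).

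[GRS] F. Guerra, L. Rosen and B. Simon, *Boundary conditions for the $P(\phi)_2$ Euclidean field theory*, Ann. Inst. H. Poincaré A 25 (1976).

[Ia] D. Iagolnitzer, *Scattering in Quantum Field Theories*, Princeton University Press, 1993.

[IM] D. Iagolnitzer and J. Magnen, *Asymptotic completeness and multiparticle structure in field theories*, Comm. Math. Phys. 110 (1987).

[IS] D. Iagolnitzer and H. P. Stapp, *Macroscopic causality and physical region analyticity in S-matrix theory*, Comm. Math. Phys. 14 (1969).

[MS] D. Mikulincer and Y. Shenfeld, *The Brownian transport map*, Probab. Theory Related Fields 190 (2024).

[Ru] D. Ruelle, *On the asymptotic condition in quantum field theory*, Helv. Phys. Acta 35 (1962).

[Sa] M. Sato, *Recent development in hyperfunction theory and its application to physics*, Lecture Notes in Physics 39, Springer, 1975.

[SZ] T. Spencer and F. Zirilli, *Scattering states and bound states in $\lambda P(\phi)_2$*, Comm. Math. Phys. 49 (1976).

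[Va] A. Vasy, *Propagation of singularities in many-body scattering in the presence of bound states*, J. Funct. Anal. 184 (2001).
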